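\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\emb}{emb}

\begin{document}

\begin{center}
{\large\bfseries AN ASYMPTOTIC FORMULA AND KOLMOGOROV BOUNDS FOR COUNTS OF LARGE SUBGRAPHS OF A RANDOM GRAPH}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
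Let $H$ be any graph of bounded degree with at most $n$ vertices, spanning graphs included, and let $X$ be the number of its copies in $G(n,p)$. We prove an asymptotic formula for $X$, with polynomially small relative error, for $p\ge Cq\log n$. Here $q$ is the spread of $H$, so for spanning graphs this is, up to the constant, the whole range in which the fractional Kahn--Kalai theorem provides a single copy. The formula involves only subgraphs with $O(\log n)$ edges, and only subgraphs of bounded size if $p\ge n^{\varepsilon}q$. In the latter range we show that $\log X$ satisfies a Kolmogorov bound with the rate that Barbour, Karo\'nski and Ruci\'nski found for a fixed graph. The proof locates the complex zeros of a random polynomial by multiplying its rotations by roots of unity.
\end{abstract}

\section{Introduction}

If a polynomial has no zeros in a disc, its logarithm is well approximated on a smaller disc by a short Taylor polynomial. Barvinok \cite{Ba16} developed this observation into a general method of approximate counting. For random polynomials, Eldar and Mehraban \cite{EM18} and Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} controlled the zeros by Jensen's formula and second moment estimates, in work on permanents and on spin glasses respectively. In this paper we use zeros to count subgraphs whose size may grow with the host graph.

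Let $G=G(n,p)$ with $0<p<1$. Let $H$ be a graph with $k\ge1$ edges, at most $n$ vertices and maximum degree at most $\Delta$. It may depend on $n$ in any way. Let $X$ be the number of copies of $H$ in $G$. We identify graphs with their edge sets, so $|S|$ is the number of edges of $S$, $V(S)$ is the set of their endpoints, and $v(S)=|V(S)|$. Connected graphs are nonempty. We write $\emb(S,U)$ for the number of injective homomorphisms (embeddings) of $S$ into $U$, and $(n)_v=n(n-1)\cdots(n-v+1)$. Put
\[
\mu(S)=\frac{\emb(S,H)}{(n)_{v(S)}},\qquad
q=\max_{\emptyset\ne S\subset H}\mu(S)^{1/|S|},\qquad
\Psi=\min_{\emptyset\ne S\subset H}n^{v(S)}p^{|S|}.
\]
For $S\subset K_n$, $\mu(S)$ is the probability that a uniformly random copy of $H$ contains $S$. We call $q$ the \emph{spread} of $H$.

For a fixed graph $H$ the distribution of $X$ is well understood. Ruci\'nski \cite{Ru88} showed that it is asymptotically normal exactly when $(1-p)\Psi\to\infty$. Barbour, Karo\'nski and Ruci\'nski \cite{BKR89} obtained the rate $((1-p)\Psi)^{-1/2}$ in the Wasserstein distance. The same rate in the Kolmogorov distance $d_K$ is due to R\"ollin \cite{Ro21} for triangles and to Privault and Serafin \cite{PS20} in general. Eichelsbacher and Redno\ss{} \cite{ER} gave a second proof by the Stein--Tikhomirov method \cite{Ti80}. In all these bounds the constant depends on $H$.

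For large $H$, the question of existence is settled up to a logarithm. Markov's inequality for the number of copies of a subgraph attaining $q$ gives $\P(X>0)\le p/q$. Conversely, Frankston, Kahn, Narayanan and Park \cite{FKNP} proved that $\P(X>0)\ge\frac12$ if $p\ge Cq\log(2k)$; see also \cite{PP24}. The value of $X$ is a finer matter. Janson \cite{Ja94} found log-normal limits for the numbers of Hamilton cycles and perfect matchings when $p$ is at least of order $n^{-1/2}$. Gao \cite{Ga13} and Gao and Sato \cite{GS16} treated further families, among them triangle factors and large matchings, in sufficiently dense random graphs. Near the threshold, Johansson, Kahn and Vu \cite{JKV} counted factors up to a factor $\ee^{O(n)}$, and Glebov and Krivelevich \cite{GK13} counted Hamilton cycles up to $\ee^{o(n)}$. The ratio $X/\E X$ is also the likelihood ratio for a planted copy of $H$. For matchings, such ratios have been studied through cluster expansions \cite{WM25} and through their moments \cite{AALRS}.

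We determine $X$ up to a factor $1+o(1)$ for every graph of bounded degree. Let $I_e$ be the indicator of $e\in G$, and put $\chi_e=I_e/p-1$. For $S\subset H$ define the signed density
\[
t_S=\frac1{(n)_{v(S)}}\sum_{\psi}\ \prod_{e\in\psi(S)}\chi_e ,
\]
where $\psi$ runs over the injections $V(S)\to[n]$, and $t_\emptyset=1$. Consider the random polynomial
\begin{equation}\label{L}
L(z)=\sum_{S\subset H}t_S\,z^{|S|}=\sum_{j=0}^kL_jz^j .
\end{equation}
It is the average of $\prod_{e\in M}(1+z\chi_e)$ over all copies $M$ of $H$ in $K_n$. Hence $L(0)=1$ and $L(1)=X/\E X$. Let $Y_j$ be the coefficient of $z^j$ in $\log L(z)$. Explicitly, with $L_j=0$ for $j>k$,
\[
Y_j=L_j-\frac1j\sum_{i=1}^{j-1}i\,Y_i\,L_{j-i}.
\]
So $Y_j$ is a polynomial in the numbers of copies in $G$ of the subgraphs of $H$ with at most $j$ edges. Our main theorem is the following.

\begin{theo}\label{main}
There is an absolute constant $c>0$ such that, for all $n,p,H$ and all $\rho\ge2$,
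\[
\P\big(L\text{ has a zero with }|z|\le\rho\big)\le 12k\exp\Big(-\frac{c\,p}{\Delta^3\rho^2q}\Big).
\]
If $L$ has no such zero, then $X>0$ and
\[
\Big|\log\frac{X}{\E X}-\sum_{j=1}^JY_j\Big|\le k\rho^{-J}\qquad\text{for every integer }J\ge0 .
\]
\end{theo}

\begin{cor}\label{formula}
Fix $\Delta$ and $A>0$. There is $C=C(\Delta,A)$ such that, if $p\ge Cq\log n$, then with probability $1-O(n^{-A})$
\[
X=\big(1+O(n^{-A})\big)\cdot\E X\cdot\exp(Y_1+\dots+Y_J),\qquad J=\lceil (A+2)\log_2n\rceil .
\]
If $p\ge n^\varepsilon q$ for a fixed $\varepsilon>0$, the same holds with the constant $J=\lceil4(A+2)/\varepsilon\rceil$.
\end{cor}

The parameter $q$ is easy to estimate. We have $\emb(S,H)\le n\Delta^{v(S)-1}$ for connected $S$, and $(n)_v\ge(n/\ee)^v$. Therefore
\[
q\le(\ee^2\Delta/n)^{1/m_1},\qquad m_1=\max_{\emptyset\ne S\subset H}\frac{|S|}{v(S)-1}.
\]
Thus the formula holds for $p\ge Cn^{-1}\log n$ for perfect matchings, Hamilton cycles and spanning trees of bounded degree. It holds for $p\ge Cn^{-2/3}\log n$ for triangle factors, and for $p\ge Cn^{-1/2}\log n$ for square grids. The factor $\log n$ cannot be lowered in general, because $G$ has isolated vertices below $n^{-1}\log n$. For particular graphs, such as triangle factors, the threshold of existence is smaller, and we do not reach it.

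The numbers $Y_1,\dots,Y_J$ can be computed by enumeration in $n^{O(J)}$ operations. For $p\ge n^\varepsilon q$, Corollary~\ref{formula} therefore gives a deterministic polynomial time algorithm which, with high probability, returns $X$ with relative error $O(n^{-A})$.

The formula is precise enough to carry the Kolmogorov bound for fixed graphs over to graphs of any size. Put
\[
\sigma^2=\sum_{S\subset H\text{ connected}}\mu(S)\Big(\frac{1-p}{p}\Big)^{|S|},
\]
let $Z$ be a standard Gaussian variable, and set $\log0=-\infty$.

\begin{theo}\label{kol}
For all $\Delta$ and $\varepsilon\in(0,1]$ there is $C=C(\Delta,\varepsilon)$ with the following property. If $p\ge(k\Psi)^\varepsilon q$, there are numbers $a$ and $\tau>0$ such that
\[
\sup_{x\in\R}\Big|\P\Big(\log\frac{X}{\E X}\le a+\tau x\Big)-\P(Z\le x)\Big|\le\frac{C}{\sqrt{(1-p)\Psi}}
\]
and $|a+\sigma^2/2|+|\tau^2-\sigma^2|\le C\sigma^2q/p$.
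\end{theo}

Since $k\Psi\le n^4$, the hypothesis holds whenever $p\ge n^{4\varepsilon}q$. For a fixed $H$ it holds with $\varepsilon=1/(2k)$ as soon as $\Psi$ is large, and the rate is that of \cite{PS20,ER}. For $p\le\frac12$ we obtain the rate $(n^2p)^{-1/2}$ for Hamilton cycles if $p\ge n^{-1+\varepsilon}$, and the rate $\min\{n^2p,n^3p^3\}^{-1/2}$ for triangle factors if $p\ge n^{-2/3+\varepsilon}$.

The idea behind Theorem~\ref{main} is as follows. Jensen's formula bounds the expected number of zeros of $L$ in terms of $\log\E|L(z)|^2$. This quantity can be of order $n/\log n$, which is far too large. But if $\zeta=\ee^{2\pi i/m}$, the product
\[
Q(z)=L(z)L(\zeta z)\cdots L(\zeta^{m-1}z)
\]
vanishes wherever $L$ does, and it is a polynomial in $z^m$. This is the product used in Graeffe's root-finding method. If the mixed moments $\E[L(z_1)\cdots L(z_{2m})]$ have no zeros in a polydisc, it follows that $\log\E|Q(z)|^2$ is exponentially small in $m$ on a smaller disc. So it suffices to study mixed moments of logarithmic order.

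Section~\ref{sec:zeros} contains this reduction and two classical tools. In Section~\ref{sec:dec} we decompose the mixed moments and show that they do not vanish. Theorem~\ref{main} is proved in Section~\ref{sec:main}. In Section~\ref{sec:kol} we combine it with the Stein--Tikhomirov bound of \cite{ER} to prove Theorem~\ref{kol}.

\section{Zero-free regions}\label{sec:zeros}

\subsection{Polymer models}

Let $\Omega$ be a finite set of \emph{sites}. Consider a finite family of \emph{polymers} $\gamma$, each with a nonempty set of sites $\Omega_\gamma\subset\Omega$ and a complex weight $w_\gamma$. The \emph{partition function} $\Xi$ is the sum of $\prod w_\gamma$ over all sets of polymers with pairwise disjoint site sets. We use a simple form of the criteria of Koteck\'y and Preiss \cite{KP86} and Dobrushin \cite{Do96}.

\begin{lem}\label{polymer}
If $\sum_{\gamma:\,\omega\in\Omega_\gamma}|w_\gamma|\,2^{|\Omega_\gamma|}\le1$ for every site $\omega$, then $\Xi\ne0$.
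\end{lem}

\begin{proof}
Let $\Xi(\Lambda)$ be the partition function of the polymers with $\Omega_\gamma\subset\Lambda$, so that $\Xi(\emptyset)=1$. We show by induction on $|\Lambda|$ that $|\Xi(\Lambda)|\ge\frac12|\Xi(\Lambda\setminus\{\omega\})|$ for all $\omega\in\Lambda$. We have
\[
\Xi(\Lambda)=\Xi(\Lambda\setminus\{\omega\})+\sum_{\gamma:\,\omega\in\Omega_\gamma\subset\Lambda}w_\gamma\,\Xi(\Lambda\setminus\Omega_\gamma).
\]
By induction, $|\Xi(\Lambda\setminus\Omega_\gamma)|\le2^{|\Omega_\gamma|-1}|\Xi(\Lambda\setminus\{\omega\})|$. The claim follows.
\end{proof}

\subsection{Falling factorials}

The normalization $1/(n)_v$ in $t_S$ is not multiplicative over the components of $S$. The next lemma lets us replace it by $n^{-v}$, even if $H$ is spanning.

\begin{lem}\label{szego}
If $f(y)=\sum_{v=0}^na_vy^v$ has no zero with $|y|\le4$, then $\sum_{v=0}^na_v\,n^v/(n)_v\ne0$.
\end{lem}

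\begin{proof}
We use the Schur--Szeg\H{o} composition theorem in the following form (\cite[\S16]{Ma66}, applied to the reversed polynomials). If $\sum_v\binom nvA_vy^v$ has no zero with $|y|\le R_1$, and $\sum_v\binom nvB_vy^v$ has none with $|y|\le R_2$, then $\sum_v\binom nvA_vB_vy^v$ has none with $|y|\le R_1R_2$.

Take $f$ as the first polynomial and $B_v=n^v/(n)_v$. The second polynomial is then $g(y)=\sum_{v=0}^n(ny)^v/v!$. For $|y|\le\frac14$ we have
\[
|\ee^{ny}-g(y)|\le4^{-n}\ee^n<\ee^{-n/4}\le|\ee^{ny}|,
\]
so $g(y)\ne0$. Hence the composition does not vanish at $y=1$.
\end{proof}

\subsection{From mixed moments to zeros}

\begin{prop}\label{roots}
Let $L$ be a random polynomial on a finite probability space, with real coefficients and $L(0)=1$. Let $m\ge1$ be an integer and $\rho,M>0$. Suppose that
\[
0<\big|\E[L(z_1)\cdots L(z_{2m})]\big|\le\ee^{2mM}\qquad\text{whenever }|z_1|,\dots,|z_{2m}|\le4\rho .
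\]
Then $L$ has a zero with $|z|\le\rho$ with probability at most $6M2^{-m}$.
\end{prop}

\begin{proof}
Let $\zeta=\ee^{2\pi i/m}$ and $Q(z)=\prod_{j=0}^{m-1}L(\zeta^jz)$. Then $Q(\zeta z)=Q(z)$ and $Q(\bar z)=\overline{Q(z)}$. Fix a complex number $u$ with $|u|=1$. There is a polynomial $h$ with $h(0)=1$ and
\[
h(x^m)=\E[Q(ux)Q(\bar ux)].
\]
By assumption, $h$ has no zero in the closed disc of radius $(4\rho)^m$. So it has an analytic logarithm there, which vanishes at $0$ and has real part at most $2mM$. The Borel--Carath\'eodory inequality gives
\begin{equation}\label{small}
\log\E|Q(2\rho u)|^2\le\big|\log h\big((2\rho)^m\big)\big|\le4mM\,\frac{2^{-m}}{1-2^{-m}}\le8mM2^{-m}.
\end{equation}

Let $\mathcal Z$ be the event that $L$ has a zero with $|z|\le\rho$, and let $du$ be the uniform probability measure on the unit circle. By rotation invariance and Jensen's formula,
\[
\int\log|Q(2\rho u)|^2\,du=2m\int\log|L(2\rho u)|\,du\ge2m\log2\cdot1_{\mathcal Z}.
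\]
Take expectations, and use the concavity of the logarithm and \eqref{small}. This gives $\P(\mathcal Z)\le4M2^{-m}/\log2\le6M2^{-m}$.
\end{proof}

\section{Decomposition of the mixed moments}\label{sec:dec}

From now on $L$ is the polynomial \eqref{L}, and $\kappa=p/q$. The result of this section is the following.

\begin{prop}\label{moments}
Let $r\ge1$ be an integer, $R\ge1$ and $\kappa\ge2^{33}\Delta^3rR^2$. Then
\[
0<\big|\E[L(z_1)\cdots L(z_r)]\big|\le\ee^{rk}\qquad\text{whenever }|z_1|,\dots,|z_r|\le R .
\]
\end{prop}

We will use two elementary facts. By the definition of $q$, every graph $S$ satisfies
\begin{equation}\label{spread}
\emb(S,H)\le n^{v(S)}q^{|S|}.
\end{equation}
Next, in a graph of maximum degree at most $D$, at most $(\ee D)^{j-1}$ connected sets of $j$ vertices contain a given vertex (see e.g.\ \cite[Lemma~2.1]{BCKL}). Apply this to the line graph of a graph $U$ of maximum degree at most $d$. Then each edge $e$ of $U$ lies in at most $(6d)^{j-1}$ connected subgraphs with $j$ edges, and so
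\begin{equation}\label{conn}
\sum_{T\subset U\text{ connected},\ e\in T}(12d)^{1-|T|}\le2 .
\end{equation}

\begin{defn}
Regard $V(H)$ and $[n]$ as disjoint. A \emph{piece} is a triple $(i,F,\psi)$ consisting of a \emph{colour} $i\in[r]$, a connected graph $F\subset H$ and an injection $\psi:V(F)\to[n]$. Its \emph{sites} are the pairs $(i,u)$ with $u\in V(F)$, the pairs $(i,x)$ with $x\in\psi(V(F))$, and the edges of $\psi(F)$. We say that it \emph{covers} these edges.

A set of pieces is \emph{admissible} if no two of them share a site of the first or second kind. A \emph{polymer} is a nonempty admissible set that covers no edge exactly once, and that is connected when two pieces are joined whenever they cover a common edge. Its sites are those of its pieces.
\end{defn}

For a polymer $\gamma$, let $\Gamma\subset K_n$ be the set of covered edges, and let $m_e$ be the number of pieces covering $e$. Put
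\[
s=\sum_{(i,F,\psi)\in\gamma}|F|,\qquad \nu=\sum_{(i,F,\psi)\in\gamma}v(F),\qquad \ell=s-|\Gamma|=\sum_{e\in\Gamma}(m_e-1).
\]
Since $m_e\ge2$ on $\Gamma$, we have $|\Gamma|\le\ell$ and $s\le2\ell$. Also $\nu\le2s$, and $\gamma$ has at most $5s$ sites. The edges covered by any admissible set form a graph of maximum degree at most $r\Delta$.

\begin{lem}\label{count}
Suppose that $rq\le1$, and let $\theta=2^{-15}/(r\Delta^3)$. For every site $\omega$,
\[
\sum_{\gamma:\,\omega\in\Omega_\gamma}n^{-\nu}\,(\theta/q)^{\ell}\le1 .
\]
\end{lem}

\begin{proof}
We describe a random procedure that outputs each polymer having the site $\omega$ with probability at least $n^{-\nu}(\theta/q)^\ell$. This implies the lemma. Put $t=1/(12r\Delta)$.

\emph{The procedure.} Choose a first piece $(i,F,\psi)$ having the site $\omega$, with probability $n^{-v(F)}(12\Delta)^{-|F|}$. These numbers sum to at most $1$. Indeed, by \eqref{conn} the sum of $(12\Delta)^{-|F|}$ over all connected $F\subset H$ through a given edge is at most $1/(6\Delta)$. Through a given vertex it is at most $1/6$. So the total probability is at most $1/6$ if $\omega=(i,u)$, and at most $v(H)/(6n)$ if $\omega=(i,x)$. If $\omega$ is an edge of $K_n$, it is at most $2rk/n^2\le rq$, by \eqref{spread}.

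Let $U$ denote the set of edges covered so far. As long as there is an unexamined pair $(e,i)\in U\times[r]$, examine the first one in some fixed order. With probability $1-1/(2r)$ do nothing. Otherwise create a piece $(i,F,\psi)$ as follows.
\begin{enumerate}
\item Choose a connected $T_0\subset U$ containing $e$, with probability $\frac12t^{|T_0|-1}$.
\item Choose an embedding of $T_0$ into $H$ uniformly. On its image, let $\psi$ be its inverse.
\item Choose a connected $F\subset H$ containing $\psi^{-1}(e)$, with probability $\frac12(12\Delta)^{1-|F|}$. Then choose a subset $F'\subset F$ uniformly.
\item On each component $S$ of $F'$, let $\psi$ be a uniformly chosen embedding of $S$ into $U$.
\item Map the remaining vertices of $F$ independently and uniformly into $[n]$.
\end{enumerate}
By \eqref{conn}, the probabilities in steps 1 and 3 sum to at most $1$. The procedure is aborted with any leftover probability. It is also aborted if a choice is impossible, if the choices do not define a piece, or if the set of pieces ceases to be admissible. When no unexamined pair remains, it outputs the set of pieces created.

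\emph{A run that produces $\gamma$.} Start with a piece of $\gamma$ having the site $\omega$. When $(e,i)$ is examined, create the piece $(i,F,\psi)$ of $\gamma$ that covers $e$, if there is one and it has not yet been created. Otherwise do nothing. To create the piece, put $T=\psi(F)\cap U$, let $T_0$ be the component of $T$ containing $e$, and let $F'=\psi^{-1}(T\setminus T_0)$. Since $\gamma$ is connected, all its pieces are created. The sizes $|T|$ sum to $\ell$.

There are $r|\Gamma|$ examinations. So the decisions to do nothing have joint probability at least $(1-1/(2r))^{r|\Gamma|}\ge2^{-|\Gamma|}$. The creation of a piece other than the first, including the factor $1/(2r)$, has probability at least
\[
\frac{t^{|T_0|}}{\emb(T_0,H)}\cdot(24\Delta)^{-|F|}\cdot n^{v(T)-v(F)}\prod_S\frac1{\emb(S,\Gamma)},
\]
where $S$ runs over the components of $F'$. For connected $S\subset H$ define
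\[
x(S)=t^{|S|}\,\frac{\emb(S,\Gamma)}{\emb(S,H)} .
\]
Apply \eqref{spread} to $T_0$ and to each $S$, and use $x\le\ee^x$. The last probability is then at least
\begin{equation}\label{piece}
(24\Delta)^{-|F|}\,n^{-v(F)}\,(t/q)^{|T|}\exp\Big(-\sum_Sx(S)\Big).
\end{equation}

The components $S$ that occur in all the pieces of one colour are distinct subgraphs of $H$. The quotient in $x(S)$ equals the number of copies of $S$ in $\Gamma$ divided by the number of its copies in $H$. Grouping by isomorphism type and using \eqref{conn}, we find that the sum of all $x(S)$ occurring in the run is at most
\[
r\sum_{S\subset H\text{ connected}}x(S)\le r\sum_{S\subset\Gamma\text{ connected}}t^{|S|}\le2rt|\Gamma|\le|\Gamma|\log2 .
\]
Multiplying the bounds \eqref{piece} and including the first piece, we see that the run has probability at least
\[
4^{-|\Gamma|}(24\Delta)^{-s}\,n^{-\nu}(t/q)^\ell\ge n^{-\nu}\Big(\frac{t}{4(24\Delta)^2q}\Big)^{\ell}\ge n^{-\nu}(\theta/q)^\ell.\qedhere
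\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{moments}]
Expand $L(z_1)\cdots L(z_r)$ by \eqref{L}. A term is given by graphs $S_i\subset H$ and injections $\psi_i:V(S_i)\to[n]$, for $i\in[r]$. Splitting each $S_i$ into its components identifies the terms with the admissible sets $\mathcal P$ of pieces. Fix $z_1,\dots,z_r$ and define
\[
\Xi(y_1,\dots,y_r)=\sum_{\mathcal P}w_{\mathcal P},\qquad
w_{\mathcal P}=\prod_{(i,F,\psi)\in\mathcal P}z_i^{|F|}\Big(\frac{y_i}n\Big)^{v(F)}\prod_{e}\E[\chi_e^{m_e}],
\]
where $m_e$ counts the pieces of $\mathcal P$ covering $e$. This polynomial has degree at most $n$ in each $y_i$. The mixed moment is obtained from it by replacing each power $y_i^v$ by $n^v/(n)_v$.

If $m_e=1$ for some $e$, then $w_{\mathcal P}=0$. Every other admissible set splits uniquely into polymers with disjoint site sets, and its weight is the product of theirs. Conversely, a union of polymers with disjoint site sets is admissible. So $\Xi$ is a polymer partition function.

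Let $|y_i|\le4$ for all $i$. Since $|\chi_e|\le1/p$ and $\E\chi_e^2\le1/p$, we have $|\E\chi_e^m|\le p^{1-m}$ for $m\ge2$. Hence every polymer satisfies
\[
|w_\gamma|\,2^{|\Omega_\gamma|}\le(16R)^s\,n^{-\nu}p^{-\ell}\,2^{5s}\le n^{-\nu}\big(2^{18}R^2/p\big)^\ell\le n^{-\nu}(\theta/q)^\ell .
\]
Also $rq\le r/\kappa\le1$. By Lemmas~\ref{count} and~\ref{polymer}, $\Xi$ has no zero in the polydisc $|y_i|\le4$.

Apply Lemma~\ref{szego} to the variable $y_1$. The resulting polynomial in $y_2,\dots,y_r$ again has no zero in the polydisc of radius $4$. After $r$ such steps we conclude that the mixed moment is not zero.

For the upper bound, note that $n^v/(n)_v\le4^v$. So the modulus of the mixed moment is at most $\exp(\sum_\gamma|w_\gamma|)$, with the weights taken at $y_1=\dots=y_r=4$. Every polymer has one of the at most $2rk$ sites $(i,u)$. By the estimate above, the polymers having a given site have total absolute weight at most $\frac12$. Thus $\sum_\gamma|w_\gamma|\le rk$.
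\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $m=\lfloor\kappa/(2^{38}\Delta^3\rho^2)\rfloor$. If $m\ge1$, then Proposition~\ref{moments} applies with $r=2m$ and $R=4\rho$. By Proposition~\ref{roots} with $M=k$, the probability of a zero with $|z|\le\rho$ is at most $6k2^{-m}$. This is also true if $m=0$. The first assertion follows with $c=2^{-38}\log2$.

Suppose that there is no such zero. Write $L(z)=\prod_l(1-z/\xi_l)$, with at most $k$ factors and all $|\xi_l|>\rho$. Then $Y_j=-\frac1j\sum_l\xi_l^{-j}$, so $|Y_j|\le k\rho^{-j}$. On $[0,1]$ the polynomial $L$ is real and does not vanish, so it is positive there. Therefore $X>0$ and $\log(X/\E X)=\sum_{j\ge1}Y_j$. Finally, $\sum_{j>J}k\rho^{-j}\le k\rho^{-J}$ because $\rho\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{formula}]
Use $k\le n^2$, and apply Theorem~\ref{main} with $\rho=2$ in the first case and $\rho=n^{\varepsilon/4}$ in the second.
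\end{proof}

\section{Proof of Theorem~\ref{kol}}\label{sec:kol}

In this section, the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $\Delta$ and $\varepsilon$. We may assume that $(1-p)\Psi$ exceeds a large constant, since otherwise the theorem holds with $a=-\sigma^2/2$ and $\tau=\sigma$. Then $n$ and $\kappa$ are large, and $k\Psi\le\kappa^{1/\varepsilon}$. Put
\[
J=2\lceil8/\varepsilon\rceil,\qquad P=Y_1+\dots+Y_J,\qquad a=\E P,\qquad \tau^2=\Var P .
\]
Let $\T$ be the set of connected subgraphs of $H$ with at most $J$ edges. Each vertex of $H$ lies in $O(1)$ of them, and $|\T|\lesssim k\lesssim n$. Define
\[
\beta(T)=\mu(T)p^{-|T|},\qquad \delta=\max_{T\in\T}\beta(T)\le1/\kappa .
\]
We will write $P$ as a sum of locally dependent terms and show that its distance from the normal law is $O(\delta/\sigma)$. First we compare the parameters.

\begin{lem}\label{param}
We have
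\[
(1-p)\sum_{T\in\T}\beta(T)\lesssim\sigma^2,\qquad
\frac\delta\sigma\lesssim\frac1{\sqrt{(1-p)\Psi}},\qquad
\sigma\gtrsim\frac1\Psi .
\]
The graphs with more than $J/2$ edges contribute $O(\sigma^2/\kappa)$ to the sum defining $\sigma^2$.
\end{lem}

\begin{proof}
For $p\le\frac12$ the first bound holds term by term. For $p>\frac12$ we have $\beta(T)\lesssim k/n^2$, while the single edges alone give $\sigma^2\ge(1-p)k^2/n^2$.

A graph $T\in\T$ has $\gtrsim\mu(T)n^{v(T)}\ge\beta(T)\Psi$ copies in $H$. So the first bound gives $\sigma^2\gtrsim(1-p)\delta^2\Psi$, which is the second.

By \eqref{spread}, $n^{v(S)}p^{|S|}\ge\kappa^{|S|}$ for all $S\subset H$. A graph attaining $\Psi$ is therefore connected and has at most $1/\varepsilon$ edges. Hence $\delta\ge1/\Psi$, and the third bound follows from the second.

The graphs with more than $J/2$ edges contribute at most $\sum_{j>J/2}k(6\Delta/\kappa)^j\lesssim k\kappa^{-8/\varepsilon-1}$. This is $O(\sigma^2/\kappa)$ by the third bound.
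\end{proof}

In the rest of the proof, pieces have no colour. A piece is a pair $\pi=(F,\psi)$ with $F\in\T$ and $\psi:V(F)\to[n]$ injective. We put $v(\pi)=v(F)$ and $\chi^\pi=\prod_{e\in\psi(F)}\chi_e$. Two pieces \emph{conflict} if they share a vertex of $H$ or if their images share a vertex of $K_n$. A \emph{cluster} is a nonempty sequence $\eta=(\pi_1,\dots,\pi_m)$ of pieces with at most $J$ edges in total. Let $\chi^\eta=\prod_i\chi^{\pi_i}$, and let $c(\eta)$ be the number of components of its conflict graph on $[m]$.

The next lemma is a Mayer expansion. The approximate factorization of factorials in its proof is also used by F\'eray \cite{Fe18}.

\begin{lem}\label{mayer}
There are real numbers $\alpha_\eta$ such that
\[
P=\sum_\eta\alpha_\eta\chi^\eta,\qquad|\alpha_\eta|\lesssim n^{1-c(\eta)}\prod_in^{-v(\pi_i)} .
\]
For a single piece, $\alpha_{(\pi)}=1/(n)_{v(\pi)}$. For two conflicting pieces, $\alpha_{(\pi,\pi')}=-\frac12\alpha_{(\pi)}\alpha_{(\pi')}$.
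\end{lem}

\begin{proof}
Split $S$ into components in \eqref{L}. Up to order $z^J$, we find that $L(z)-1$ is the sum over all clusters $\eta=(\pi_1,\dots,\pi_m)$ of
\begin{equation}\label{term}
\frac1{m!}\prod_{i=1}^m\frac{z^{|F_i|}\chi^{\pi_i}}{(n)_{v_i}}\cdot\Lambda(\eta),\qquad
\Lambda(\eta)=1_{\{\text{no conflict}\}}\,\frac{\prod_i(n)_{v_i}}{(n)_{v_1+\dots+v_m}},
\end{equation}
where $\pi_i=(F_i,\psi_i)$ and $v_i=v(\pi_i)$.

Extend $\lambda(v)=-\log(n)_v$ to real $v\in[0,2J]$ by means of the Gamma function. For $j\ge2$, its $j$-th derivative is $O(n^{1-j})$. For $B\subset[m]$ with $|B|\ge2$, the iterated difference
\[
u_B=\sum_{A\subset B}(-1)^{|B\setminus A|}\,\lambda\Big(\sum_{i\in A}v_i\Big)
\]
is therefore $O(n^{1-|B|})$. By M\"obius inversion, the quotient in $\Lambda(\eta)$ equals $\exp(\sum_{|B|\ge2}u_B)$. Put $f_B=-1$ if $B$ is a conflicting pair, and $f_B=\ee^{u_B}-1$ otherwise. Then $\Lambda(\eta)=\prod_{|B|\ge2}(1+f_B)$, and $f_B$ is a symmetric function of the pieces indexed by $B$.

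Expand this product as a sum over hypergraphs on $[m]$. By the exponential formula, $\log L(z)$ is given up to order $z^J$ by the terms \eqref{term}, with the sum restricted to connected hypergraphs. In a connected hypergraph, the hyperedges $B$ that are not conflicting pairs satisfy $\sum(|B|-1)\ge c(\eta)-1$. This gives the bound. The two special values are immediate.
\end{proof}

Call two clusters \emph{adjacent} if they cover a common edge of $K_n$. For $1\le h\le6$ let
\[
\Sigma_h=\sum_{(\eta_1,\dots,\eta_h)}|\alpha_{\eta_1}\cdots\alpha_{\eta_h}|\;\E|\chi^{\eta_1}\cdots\chi^{\eta_h}|,
\]
where the sum runs over the tuples whose adjacency graph on $[h]$ is connected. Let $\Sigma_h'$ be the part of this sum in which there are at least three pieces in total and no edge is covered exactly once.

\begin{lem}\label{sums}
We have $\Sigma_h\lesssim\sigma^2\delta^{h-2}$ for $2\le h\le6$, and $\Sigma_1'+\Sigma_2'\lesssim\sigma^2\delta$.
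\end{lem}

\begin{proof}
Let $h\ge2$. Join the pieces of each cluster $\eta$ by a spanning tree in which $c(\eta)-1$ links are declared \emph{free} and all other links join conflicting pieces. Connect these trees by $h-1$ \emph{edge links}, each joining two pieces that cover a common edge. There are $O(1)$ possibilities for the lengths of the clusters and the resulting tree with its link types, so we may fix them.

Number all the pieces $(F_i,\psi_i)$ so that the first two are joined by an edge link and every later one is linked to an earlier one. Let $U_i$ be the set of edges covered by the pieces before the $i$-th. For $m\ge1$ we have $\E|\chi_e|^m\le2(1-p)p^{1-m}$. By Lemma~\ref{mayer}, the summand is therefore
\[
\lesssim(1-p)\,n^{-\#\{\text{free links}\}}\prod_in^{-v(F_i)}p^{-|\psi_i(F_i)\cap U_i|}.
\]
We sum over the pieces from the last to the first.

Fix $U\subset K_n$ of bounded size. A piece with $T=\psi(F)\cap U\ne\emptyset$ is determined by $T$, an embedding of $T$ into $H$, one of $O(1)$ choices of $F$, and the images of $v(F)-v(T)$ further vertices. Hence
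\begin{equation}\label{link}
\begin{split}
\sum_{(F,\psi):\,\psi(F)\cap U\ne\emptyset}n^{-v(F)}p^{-|\psi(F)\cap U|}
&\lesssim\sum_{T\subset U,\ 1\le|T|\le J}\frac{\emb(T,H)}{n^{v(T)}p^{|T|}}\\
&\lesssim\sum_{T\subset U\text{ connected},\ |T|\le J}\beta(T)\ \lesssim\ \delta .
\end{split}
\end{equation}
For the second step, bound the quotient by the product of the quotients of the components of $T$. Each of these is at most $1$, by \eqref{spread}.

Now consider the pieces that cover no edge of $U$. Over those in conflict with a given piece, the sum of $n^{-v(F)}$ is $O(1+k/n)=O(1)$. Over all of them it is $O(k)$, which becomes $O(1)$ after multiplication by the factor $1/n$ of a free link.

So each piece after the second contributes a factor $O(1)$, and a factor $O(\delta)$ if it is required to cover an edge of an earlier piece. By the second line of \eqref{link} and Lemma~\ref{param}, the first two pieces and the factor $1-p$ together contribute
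\[
\lesssim(1-p)\sum_{F\in\T}\ \sum_{T\subset F\text{ connected}}\beta(T)\lesssim\sigma^2 .
\]
There are $h-2$ further edge links. This proves the first assertion.

In $\Sigma_2'$ the last piece is not one of the first two, and all its edges are covered by earlier pieces. This gives an additional factor $\delta$. In $\Sigma_1'$ some two pieces cover a common edge. They conflict, so we can choose the spanning tree to contain their link, and treat it as an edge link. The same argument then applies.
\end{proof}

\begin{cor}\label{meanvar}
We have $a=-\sigma^2/2+O(\sigma^2/\kappa)$ and $\tau^2=\sigma^2+O(\sigma^2/\kappa)$.
\end{cor}

\begin{proof}
Expand $\E P$ and $\Var P$ by Lemma~\ref{mayer}. Clusters that are not adjacent are independent, and a term vanishes if it covers some edge exactly once. By independence of the edges and the inequality $\E|\chi_e|^m\,\E|\chi_e|^{m'}\le\E|\chi_e|^{m+m'}$, any two monomials $V,V'$ in the variables $\chi_e$ satisfy
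\begin{equation}\label{positive}
\E|V|\,\E|V'|\le\E|VV'| .
\end{equation}
So the terms with at least three pieces contribute $O(\Sigma_1'+\Sigma_2')=O(\sigma^2/\kappa)$.

The remaining terms consist of two pieces with the same image $S\subset K_n$. The numbers $\alpha_{(\pi)}$ of the pieces with image $S$ sum to $\mu(S)$. Thus these terms contribute
\[
\sum_{S\subset K_n\text{ connected},\ |S|\le J}\mu(S)^2\Big(\frac{1-p}p\Big)^{|S|}=\sum_{S\in\T}\mu(S)\Big(\frac{1-p}p\Big)^{|S|}
\]
to the variance. To the mean they contribute $-\frac12$ times the same sum restricted to $|S|\le J/2$. Now apply the last assertion of Lemma~\ref{param}.
\end{proof}

We need the following bound of Eichelsbacher and Redno\ss. It is Corollary~2.4 combined with Lemma~3.3 in the arXiv version of \cite{ER}, specialized to dependency neighbourhoods.

\begin{theo}[\cite{ER}]\label{ST}
Let $W=\sum_jX_j$ be a finite sum of bounded centred random variables, with $\E W^2=1$. Suppose there are index sets $N_j$ such that $X_j$ is independent of $(X_l)_{l\notin N_j}$ and, for $j'\in N_j$, the pair $(X_j,X_{j'})$ is independent of $(X_l)_{l\notin N_j\cup N_{j'}}$. Put $Z_j=\sum_{l\in N_j}X_l$, $Z_{jj'}=\sum_{l\in N_j\cup N_{j'}}X_l$ and
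\[
\mathcal H_t=i\sum_j\sum_{j'\in N_j}\Big(X_jX_{j'}f_t(Z_j)-\big(X_jX_{j'}-\E[X_jX_{j'}]\big)g_t(Z_{jj'})\Big),
\]
where $g_t(x)=\int_0^x\ee^{-ity}\,dy$ and $f_t(x)=\int_0^1g_t(ux)\,du$. If $A,B>0$ satisfy $|\E\mathcal H_t|\le A$ and $\Var\mathcal H_t\le B^2$ for all $t\in\R$, then $d_K(W,Z)\le C(A+B/A)$, with an absolute constant $C$.
\end{theo}

For subgraph counts, the variance of $\mathcal H_t$ is estimated in \cite{ER} by positive association. Our coefficients have both signs, so we use the Efron--Stein inequality instead.

\begin{proof}[Proof of Theorem~\ref{kol}]
The assertions on $a$ and $\tau$ are Corollary~\ref{meanvar}. In particular $\tau\gtrsim\sigma$. Apply Theorem~\ref{ST} to $W=(P-a)/\tau$, with $X_\eta=\alpha_\eta(\chi^\eta-\E\chi^\eta)/\tau$ and with $N_\eta$ the set of clusters adjacent to $\eta$. The functions $f_t$ and $g_t$ are $1$-Lipschitz and vanish at $0$. Hence
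\begin{equation}\label{major}
|\mathcal H_t|\le\sum_\eta\ \sum_{\eta'\in N_\eta}\ \sum_{\eta''\in N_\eta\cup N_{\eta'}}\big(2|X_\eta X_{\eta'}|+\E|X_\eta X_{\eta'}|\big)|X_{\eta''}| .
\end{equation}
By \eqref{positive} and Lemma~\ref{sums}, $\E|\mathcal H_t|\lesssim\Sigma_3/\tau^3\lesssim\delta/\sigma$.

For an edge $e$ of $K_n$, let $D_e$ be the part of the sum \eqref{major} in which one of $\eta,\eta',\eta''$ covers $e$. Write $G+e$ and $G-e$ for $G$ with $e$ present and absent. Then
\[
|\mathcal H_t(G+e)-\mathcal H_t(G-e)|\le D_e(G+e)+D_e(G-e).
\]
Indeed, if $\eta$ or $\eta'$ covers $e$, we bound the two values of the corresponding term of $\mathcal H_t$ separately. Otherwise only the arguments of $f_t$ and $g_t$ change, and we use the Lipschitz property. Since $p(1-p)(x+y)^2\le px^2+(1-p)y^2$, the Efron--Stein inequality gives
\[
\Var\mathcal H_t\le p(1-p)\sum_e\E|\mathcal H_t(G+e)-\mathcal H_t(G-e)|^2\le\sum_e\E D_e^2 .
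\]
Two triples that both cover $e$ form a connected $6$-tuple of clusters, and each $6$-tuple arises for $O(1)$ edges $e$. By \eqref{positive} and Lemma~\ref{sums},
\[
\Var\mathcal H_t\lesssim\Sigma_6/\tau^6\lesssim(\delta/\sigma)^4 .
\]
So we can take for $A$ and $B$ constant multiples of $\delta/\sigma$ and $(\delta/\sigma)^2$. With Lemma~\ref{param} we obtain
\[
d_K(W,Z)\lesssim\frac\delta\sigma\lesssim\frac1{\sqrt{(1-p)\Psi}} .
\]

Finally, apply Theorem~\ref{main} with $\rho=\kappa^{1/4}$. The exceptional event has probability at most $12k\exp(-c\sqrt\kappa/\Delta^3)\lesssim1/\Psi$. Outside it,
\[
\frac1\tau\Big|\log\frac X{\E X}-P\Big|\le\frac{k\kappa^{-J/4}}\tau\lesssim k\Psi\,\kappa^{-4/\varepsilon}\le\frac1\Psi .
\]
As $Z$ has a bounded density, replacing $P$ by $\log(X/\E X)$ increases the Kolmogorov distance by at most $O(1/\Psi)$. This completes the proof.
\end{proof}

\begin{rem}
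Corollary~\ref{formula} also holds for the uniform random graph with $m$ edges, where $p=m/\binom n2$. Indeed, $m$ is the most likely number of edges of $G(n,p)$, so conditioning on it multiplies the exceptional probability by at most $n^2$. This is absorbed by a larger constant $C$. Isolated vertices may be allowed in $H$ throughout, since they only multiply $X$ by a deterministic factor.
\end{rem}

\end{document}
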